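\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{proto}{Proto-theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nash}{\mathcal{N}}

\begin{document}
\title[Local monotonicity for collapsed Ricci flows]{Local monotonicity and pseudolocality for collapsed Ricci flows on spin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local monotonicity formula for Ricci flow on spin manifolds that remains effective in collapsed regions. It implies that a flat ball of radius $r$ stays nearly flat for a time of order $rL/\log(2L/\iota)$, whatever the metric outside the ball. Here $\iota$ is the injectivity scale and $L\le r$ is the length below which loops have trivial spin holonomy. This is optimal up to the logarithm, and without the spin hypothesis the time can be as short as $r\iota$. We also show that a region with an almost harmonic unit spinor and a lower scalar curvature bound retains its volume, with constants depending only on the dimension.
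\end{abstract}
\maketitle

\section{Introduction}

A main purpose of a local monotonicity formula is to prove a local regularity theorem. For Ricci flow, Ecker, Knopf, Ni and Topping \cite{EKNT} obtain such formulas by pairing a solution or subsolution of the conjugate heat equation with a test function and integrating by parts. Their densities, like Perelman's entropy and reduced volume \cite{P}, compare a flow with Euclidean space. So they say little about a region that is flat but collapsed. Two examples show what a formula for such regions has to detect.

\begin{example}\label{sphere}
Close up a flat cylinder of circumference $\iota$ and length $3r\gg\iota$ with two small caps. The resulting sphere has area at most $Cr\iota$, so under Ricci flow it shrinks to a point by time $Cr\iota\ll r^2$. This example of Topping (see \cite{Top,Lu}) shows that Perelman's pseudolocality theorem fails without a lower volume bound.
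\end{example}

\begin{example}\label{torus}
Close up the same cylinder to a flat torus. Then nothing moves.
\end{example}

The central balls of radius $r$ in these examples are isometric, so no local Riemannian invariant separates them. Spinors do. Parallel transport of spinors around the short circle is $-1$ on the sphere, and it is $+1$ for a suitable spin structure on the torus.

Here is a formal way to use this. On a closed spin manifold evolving by Ricci flow, let a spinor $\psi$ with $|\psi|\le1$ solve the heat equation
\begin{equation}\label{heat}
\partial_t\psi=\Delta\psi,\qquad\Delta=-\nabla^*\nabla .
\end{equation}
Its loss of length $q:=1-|\psi|^2$ records the holonomy that it has met. Let $D$ be the Dirac operator and put $J_i:=\langle e_i\cdot D\psi,\psi\rangle$. The Lichnerowicz formula gives the balance law
\begin{equation}\label{balance}
\partial_t(q\,d\mu)=\Big(2\dv J+2|D\psi|^2-\tfrac12R(1+q)\Big)d\mu .
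\end{equation}
Integration by parts and the Cauchy--Schwarz inequality then give the following.

\begin{proto}
As long as $R\ge0$ and $4|D\psi|^2\le R(1-|\psi|^2)$, every test function $\varphi>0$ satisfies
\begin{equation}\label{formal}
\frac{d}{dt}\int q\varphi\,d\mu\le\int q\Big(\partial_t\varphi+\frac{|\nabla\varphi|^2}{2\varphi}-\frac R2\varphi\Big)d\mu .
\end{equation}
\end{proto}

Thus the measure $q\,d\mu$ obeys an inequality like the one that Brakke's formula \cite{Br} gives for the area of a surface moving by mean curvature. It can enter a region only at a Gaussian rate. We will see that the hypothesis of the proto-theorem is preserved by Ricci flow and can be localized. The rigorous statement is Theorem~\ref{mono}.

\medskip
Our main application is a pseudolocality theorem in which, up to a logarithm, the injectivity radius gives way to the length of the shortest loop with nontrivial spin holonomy. We write $B_t(x,r)$ and $\Vol_t$ for balls and volumes with respect to $g(t)$.

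\begin{theorem}\label{main}
There is $c=c(n)>0$ with the following property. Let $(\M^n,g(t))$, $0\le t\le\bar t$, be a Ricci flow on a closed spin manifold, and let $0<\iota\le L\le r$. Suppose that at time $0$ the ball $B=B_0(x,r)$ is flat and contains no geodesic loop shorter than $\iota$, and that parallel transport of spinors around every loop in $B$ of length at most $L$ is the identity. Then
\[
|\Rm|\le r^{-2}\quad\text{and}\quad\tfrac12g(0)\le g(t)\le2g(0)\qquad\text{on }B_0(x,r/8)
\]
for all $t\in[0,\bar t]$ such that
\begin{equation}\label{time}
t\le\frac{c\,rL}{\log(2L/\iota)} .
\end{equation}
\end{theorem}

Nothing is assumed about the metric outside $B$. For a ball in $T^k\times\mathbb R^{n-k}$ on which the ambient spin structure is periodic, one may take $L=r$. The ball then lasts for time $cr^2/\log(2r/\iota)$. Perelman's theorem, applied at the injectivity scale, gives time $c\iota^2$.

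Our second application needs no flatness and does not involve $\iota$.

\begin{theorem}\label{volume}
There is $C=C(n)$ with the following property. Let $(\M^n,g(t))$, $0\le t\le\bar t$, be a Ricci flow on a closed spin manifold. Suppose that at time $0$ the ball $B=B_0(x,r)$ carries a spinor $\sigma$ with
\[
|\sigma|=1,\qquad|D\sigma|^2\le\Lambda,\qquad R\ge-\Lambda\qquad\text{on }B .
\]
Then for every Borel set $A\subset B_0(x,r/2)$ and $t\in(0,\bar t]$,
\[
\Vol_t(A)\ge\Vol_0(A)-C\big(\sqrt{\Lambda t}+e^{-r/(C\sqrt t)}\big)\Vol_0(B).
\]
If $\Lambda=0$, the expression in parentheses may be replaced by $e^{-r^2/(Ct)}$.
\end{theorem}

The next examples indicate the scope of these results.

\begin{example}
Let $n\ge3$. Take the sphere of Example~\ref{sphere} with circumference $2L$, and multiply it by $n-2$ circles of length $\iota$ with periodic spin structures. The hypotheses of Theorem~\ref{main} hold, and the curvature blows up everywhere by time $CrL$. So \eqref{time} is optimal up to the logarithm for all $\iota\le L\le r$.
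\end{example}

\begin{example}
The Kummer construction exhibits a neck $T^3\times(0,1)$ in the K3 manifold on which the spin structure is periodic. Theorem~\ref{main} applies with $L=r$ to any metric that is a long thin flat product there. Since K3 is simply connected, no covering of the ambient manifold removes this collapse.
\end{example}

\begin{example}
Theorem~\ref{volume} applies with $\Lambda=0$ to any region with a parallel spinor, however collapsed or highly curved. It also applies to a product of a ball and a nilmanifold with its left-invariant spin structure. There $\Lambda$ depends on the structure constants but not on the lattice.
\end{example}

We do not know whether the logarithm in \eqref{time} can be removed, and we prove a pointwise estimate only for flat regions.

\medskip
Pseudolocality is due to Perelman \cite[\S10]{P}. Lu \cite{Lu} allows any positive volume ratio, with constants depending on it. Huang and Peng \cite{HP1,HP2} have recently removed the assumption of bounded curvature for complete flows, under noncollapsing hypotheses. For smoothing of collapsed metrics by means of local covers, see the survey \cite{HRW}.

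Several ideas used here come from elsewhere. That a periodic spin structure protects a small circle from being capped off is Witten's observation about the Kaluza--Klein vacuum \cite{Wi}; see also Dai's positive mass theorem \cite{Dai}. Dai, Wang and Wei \cite{DWW} use parallel spinors to prove stability of Ricci-flat metrics. Baldauf and Ozuch \cite{BO,Bal} relate weighted harmonic spinors to Perelman's energy. Our inequality between $D\psi$ and $R$ is a spinorial relative of estimates for $\Delta u$ in \cite{BZ} and for the divergence of a vector field in \cite{HP1}. Its localization follows Chen's argument for scalar curvature \cite{Chen}. We also use entropy estimates of Hein--Naber \cite{HN} and Bamler \cite{Bam}.

\medskip
Section~\ref{S2} derives the monotonicity formula, and Section~\ref{S3} turns it into a local integral estimate. Theorem~\ref{volume} follows in Section~\ref{S4}. Section~\ref{S5} contains an $\varepsilon$-regularity lemma, which is used in Section~\ref{S6} to prove Theorem~\ref{main}. The Appendix (Section~\ref{S7}) states the estimates that we quote.

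\section{Derivation of the monotonicity formula}\label{S2}

Throughout, $(\M^n,g(t))$ is a Ricci flow on a closed connected spin manifold, $\Box:=\partial_t-\Delta$, and $C$ denotes constants depending only on $n$. We regard the complex spinor bundle as a real Euclidean bundle, of rank $N$. Orthonormal frames evolving by $\partial_te_i=\Rc(e_i)$ identify the spinor bundles at different times. This identification preserves inner products and Clifford multiplication, and it gives the meaning of $\partial_t\psi$.

\begin{lemma}\label{evol}
If $\psi$ solves \eqref{heat} and $q=1-|\psi|^2$, then
\begin{equation}\label{evols}
\Box q=2|\nabla\psi|^2,\qquad\Box D\psi=R_{ij}\,e_i\cdot\nabla_j\psi,
\end{equation}
and \eqref{balance} holds.
\end{lemma}

\begin{proof}
The first identity is immediate. The variation of the Dirac operator \cite{BG,BGM} is
\[
\dot D\psi=-\tfrac12\dot g_{ij}\,e_i\cdot\nabla_j\psi+\tfrac14(d\operatorname{tr}\dot g-\dv\dot g)\cdot\psi
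=R_{ij}\,e_i\cdot\nabla_j\psi-\tfrac14dR\cdot\psi .
\]
From $\Delta=-D^2+R/4$ we get $D\Delta\psi=\Delta D\psi+\frac14dR\cdot\psi$. Adding gives the second identity. Finally $\langle D^2\psi,\psi\rangle=\dv J+|D\psi|^2$, so
\[
\partial_tq=-2\langle\Delta\psi,\psi\rangle=2\dv J+2|D\psi|^2-\tfrac12R(1-q).
\]
Together with $\partial_td\mu=-R\,d\mu$, this is \eqref{balance}.
\end{proof}

In particular, $|\psi|\le1$ is preserved. Diagonalizing $\Rc$ shows that $|\Box D\psi|\le|\Rc||\nabla\psi|$. Hence, by Kato's inequality, $\eta=D\psi$ and $P=|\nabla\psi|$ satisfy
\begin{equation}\label{triple}
q\ge0,\quad\Box q=2P^2,\quad|\eta|^2\le nP^2,\quad\Box|\eta|\le|\Rc|P\ \text{ where }\eta\ne0 .
\end{equation}
We will need the next lemma for a second such triple as well.

\begin{lemma}\label{harnack}
Suppose that a smooth function $q$, a smooth section $\eta$ of a Euclidean bundle and a function $P\ge0$ satisfy \eqref{triple}. Let $0\le\theta\le1$, and let $k\ge0$ be smooth with $\Box k\ge-\theta k^2/(10n)$. If $R+k\ge0$ and $4|\eta|^2\le(R+k)q$ at time $0$, then at all later times
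\[
R+k\ge0\qquad\text{and}\qquad4|\eta|^2\le(1+\theta)^2(R+k)q .
\]
\end{lemma}

\begin{proof}
For $\lambda>0$ put $Z=(1+\theta)(R+\lambda^2q)-4\lambda|\eta|$. It suffices to show that $Z+(1+\theta)k\ge0$ for every $\lambda$. This holds initially. Since $\Box R=2|\Rc|^2$, where $\eta\ne0$ we have
\[
\Box Z\ge2\theta(|\Rc|^2+\lambda^2P^2)\ge\frac{2\theta}n(R^2+\lambda^2|\eta|^2).
\]
At a zero of $\eta$, the smooth function $(1+\theta)(R+\lambda^2q)$ touches $Z$ from above and satisfies the same inequality, so we may use it in place of $Z$. As $-Z\le2|R|+4\lambda|\eta|$, we obtain $\Box Z\ge\theta Z^2/(10n)$ wherever $Z<0$.

Let $\epsilon>0$, and suppose that $Z+(1+\theta)k+\epsilon(1+t)$ has a first zero. There $Z<-(1+\theta)k\le0$, and so
\[
0\ge\frac{\theta}{10n}\big(Z^2-(1+\theta)k^2\big)+\epsilon\ge\epsilon .
\]
This is absurd. Now let $\epsilon\searrow0$.
\end{proof}

\begin{theorem}\label{mono}
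Let $\psi$ solve \eqref{heat} with $|\psi|\le1$, and let $k\ge0$ solve $\Box k=-k^2/(50n)$. Suppose that $R+k\ge0$ and $4|D\psi|^2\le(R+k)q$ at time $0$. Then $R+k\ge0$ at all times. For every Lipschitz function $w(x,t)$ and almost every $t$,
\begin{equation}\label{monoeq}
\frac d{dt}\int qw^2\,d\mu+\frac18\int(R+k)w^2\,d\mu
\le\int q\big(2w\,\partial_tw+4|\nabla w|^2\big)d\mu+\int kw^2\,d\mu .
\end{equation}
If $k\equiv0$, then $4|D\psi|^2\le Rq$ at all times, and \eqref{formal} holds for Lipschitz $\varphi>0$.
\end{theorem}

\begin{proof}
By \eqref{balance},
\begin{equation}\label{ibp}
\frac d{dt}\int q\varphi\,d\mu=\int\Big(q\,\partial_t\varphi-2\langle J,\nabla\varphi\rangle+2|D\psi|^2\varphi-\tfrac12R(1+q)\varphi\Big)d\mu .
\end{equation}
Lemma~\ref{harnack} with $\theta=1/5$ gives $4|D\psi|^2\le Sq$, where $S=\frac32(R+k)\ge0$. Since $|J|\le|D\psi||\psi|$, for $\varphi=w^2$ we have
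\[
2|J||\nabla\varphi|\le2\sqrt{Sq(1-q)}\,|w||\nabla w|\le\tfrac14S(1-q)w^2+4q|\nabla w|^2 .
\]
The total coefficient of $w^2$ in \eqref{ibp} is therefore at most
\[
(1+q)\Big(\frac S4-\frac R2\Big)=(1+q)\Big(\frac k2-\frac{R+k}8\Big)\le k-\frac{R+k}8 .
\]
This proves \eqref{monoeq}. If $k\equiv0$, use Lemma~\ref{harnack} with $\theta=0$ and the bound $2|J||\nabla\varphi|\le\frac12R(1-q)\varphi+q|\nabla\varphi|^2/(2\varphi)$.
\end{proof}

The right side of \eqref{formal} matches the Hamilton--Jacobi equation of Perelman's reduced distance $\ell$.

\begin{corollary}
In the case $k\equiv0$, let $\ell$ be the reduced distance from a point at time $\bar t$. Then $\int(1-|\psi|^2)e^{-\ell}\,d\mu$ is nonincreasing for $t<\bar t$.
\end{corollary}

\begin{proof}
With $\tau=\bar t-t$, one has $2\ell_\tau+|\nabla\ell|^2-R=-\ell/\tau$ almost everywhere \cite[(7.5), (7.6)]{P}. Also $\ell\ge0$, because $R\ge0$. Take $\varphi=e^{-\ell}$.
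\end{proof}

\section{A local integral estimate}\label{S3}

We have no control of distances, so we build cutoff functions from a solution of the heat equation. Fix $x\in\M$ and put $B=B_0(x,8)$. Let $u$ solve $\Box u=0$ with smooth initial value $u_0$, where
\[
0\le u_0\le1,\quad u_0=0\text{ on }B_0(x,4),\quad u_0=1\text{ off }B_0(x,6),\quad|\nabla u_0|<1 .
\]

\begin{lemma}\label{cutoff}
One has $|\nabla u|\le1$ and $|\partial_tu|\le2\sqrt{R+10n/t}$.
\end{lemma}

\begin{proof}
Under Ricci flow, $\Box|\nabla u|^2=-2|\nabla\nabla u|^2$ and $\Box\Delta u=2\langle\Rc,\nabla\nabla u\rangle$. So $q=1-|\nabla u|^2$, $\eta=\frac12\Delta u$ and $P=|\nabla\nabla u|$ satisfy \eqref{triple}. Apply Lemma~\ref{harnack} with $\theta=1$ and $k=10n/(t+\epsilon)$, where $\epsilon>0$ is so small that the initial inequalities hold.
\end{proof}

Fix also a smooth function $0\le\chi\le1$, supported in $B$ and equal to $1$ on $B_0(x,7)$.

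\begin{proposition}\label{local}
Let the flow be defined on $[0,\bar t]$, where $\bar t\le T\le1$. Suppose that at time $0$ there is a unit spinor $\sigma$ on $B$, and that $|D\sigma|^2\le\Lambda$ and $R\ge-\Lambda$ on $B$. Let $0<a\le1$ with $\Lambda T\le a$, and let $\psi$ solve \eqref{heat} with initial value $\sqrt{1-a}\,\chi\sigma$. Then for every $\gamma\ge T^{-1/2}$,
\begin{multline}\label{localeq}
\sup_t\int_{\{u\le1/8\}}q\,d\mu+\int_0^{\bar t}\!\!\int_{\{u\le1/8\}}|R|\,d\mu\,dt\\
\le Ce^{C\gamma^2T}\Big(a+\frac{\Lambda T}a+e^{-1/(64T)}+e^{-\gamma/4}\Big)\Vol_0(B).
\end{multline}
\end{proposition}

\begin{proof}
Put $\Lambda'=5\Lambda/a$. Choose a smooth $k_0\ge0$ that equals $\Lambda'$ on $B_0(x,6)$ and satisfies $k_0\ge4|D\psi|^2/a-R$ on $\M$ at time $0$. Let $k$ solve $\Box k=-k^2/(50n)$ with initial value $k_0$. Since $q\ge a$ initially, Theorem~\ref{mono} applies.

We first bound $k$. The function $b=\Lambda'+300n(1+\epsilon-u)^{-2}$ satisfies $\Box b\ge-b^2/(50n)$, and it dominates $k_0$ at time $0$ when $\epsilon>0$ is small. So $k\le\Lambda'+4800n$ on $\{u\le3/4\}$. On this set, compare $k$ with
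\[
\Lambda'+4800n\exp\big(\lambda(u-\tfrac34)+\lambda^2t\big),\qquad\lambda=\frac1{8T},
\]
which is a supersolution of the heat equation. We obtain
\begin{equation}\label{kbar}
-R\le k\le\bar k:=\Lambda'+4800n\,e^{-1/(64T)}\qquad\text{on }\{u\le1/2\}.
\end{equation}
Note that $\bar kT\le C$.

The function $(\frac12-u)_+^2$ is a subsolution of the heat equation. By \eqref{kbar}, its integral grows at most by the factor $e^{\bar kt}$. Therefore
\begin{equation}\label{vol}
\Vol_t\{u\le3/8\}\le C\Vol_0(B).
\end{equation}

Now take $w=H(u)$ in \eqref{monoeq}, where $H(s)=e^{-\gamma(s-1/8)_+}\zeta(s)$. Here $\zeta$ is $1$ for $s\le1/4$, is $0$ for $s\ge3/8$, and is linear in between. By Lemma~\ref{cutoff},
\[
2w\,\partial_tw+4|\nabla w|^2\le\tfrac1{16}(R+k)H^2+68(H')^2+Ct^{-1/2}H|H'| .
\]
We have $|H'|\le\gamma H$ outside $[\frac14,\frac38]$. On that interval, $|H'|\le\gamma H+8e^{-\gamma/8}$ and $H\le e^{-\gamma/8}$. By \eqref{kbar} and \eqref{vol}, the quantity $E=\int qw^2\,d\mu$ therefore satisfies
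\[
E'+\frac1{16}\int(R+k)w^2\,d\mu\le C\Big(\gamma^2+\frac\gamma{\sqrt t}\Big)E+C\Big(\frac{e^{-\gamma/4}}{\sqrt t}+\bar k\Big)\Vol_0(B).
\]
Moreover $E(0)\le a\Vol_0(B)$ and $\gamma\sqrt T\le\gamma^2T$. Integrate this inequality. On $\{u\le1/8\}$ one has $w=1$ and $|R|\le(R+k)+\bar k$, so \eqref{localeq} follows.
\end{proof}

\section{The volume of a collapsed region}\label{S4}

The set $\{u\le1/8\}$ moves with time. To obtain a statement about a fixed set, we observe that a point can leave it only after meeting a definite amount of scalar curvature.

\begin{proof}[Proof of Theorem~\ref{volume}]
Rescale so that $r=8$, and call the time in question $T$. We may assume that $\Lambda T\le1$ and that $T$ is smaller than a dimensional constant. Otherwise the claim is trivial for large $C$.

Apply Proposition~\ref{local} on $[0,T]$. If $\Lambda>0$, take $a=\sqrt{\Lambda T}$ and $\gamma=T^{-1/2}$. If $\Lambda=0$, take $a=e^{-1/T}$ and $\gamma=c/T$ with $c=c(n)$ small. The right side of \eqref{localeq} is then at most $\epsilon\Vol_0(B)$, where respectively
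\[
\epsilon=C\big(\sqrt{\Lambda T}+e^{-1/(C\sqrt T)}\big)\qquad\text{or}\qquad\epsilon=Ce^{-1/(CT)} .
\]

For $y\in B_0(x,4)$ put $I(y,t)=\int_0^t|R|(y,s)\,ds$. As long as $I(y,t)\le1$, we have $d\mu_t\ge e^{-1}d\mu_0$ at $y$, and Lemma~\ref{cutoff} gives $u(y,t)\le2\sqrt T+4\sqrt{10nT}\le1/8$. Hence
\[
\int_{B_0(x,4)}\min\{1,I(y,T)\}\,d\mu_0\le e\,\epsilon\Vol_0(B).
\]
Since $d\mu_T/d\mu_0\ge e^{-I(y,T)}\ge1-\min\{1,I(y,T)\}$, the theorem follows.
\end{proof}

\section{An $\varepsilon$-regularity lemma}\label{S5}

An integral estimate alone does not prevent a very small singularity from forming at the edge of a regular region. We now exclude this when there is a full set of almost parallel spinors.

In this section the flow is defined on $[-2,0]$, so that $R\ge-n/2$ on $[-1,0]$. Let $\Omega\subset\M$ be a smoothly embedded copy of the closed Euclidean unit ball, with Euclidean metric $g_E$, and assume that
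\begin{equation}\label{Omega}
\tfrac12g_E\le g(t)\le2g_E\quad\text{and}\quad|\Rm|\le1\qquad\text{on }\Omega\times[-2,0].
\end{equation}
Let $y\in\Omega$, possibly a boundary point. Let $d\nu_t=(4\pi\tau)^{-n/2}e^{-f}d\mu$, with $\tau=-t$, be the conjugate heat kernel measure based at $(y,0)$, and let $\Nash(\tau)$ be its Nash entropy. Since $\Omega\subset B_0(y,3)$, facts (A1) and (A2) of the Appendix give
\begin{equation}\label{lower}
\Nash(\tau)\ge-C\quad\text{and}\quad f\ge-C\qquad(0<\tau\le1).
\end{equation}
For spinors $\psi_1,\dots,\psi_N$ we write $G:=\sum_{p,p'}|\langle\psi_p,\psi_{p'}\rangle-\delta_{pp'}|$.

\begin{lemma}\label{eps}
There is $\varepsilon=\varepsilon(n)\in(0,1)$ with the following property. Assume \eqref{Omega}, and let $\psi_1,\dots,\psi_N$ solve \eqref{heat} with $|\psi_p|\le1$. If
\begin{equation}\label{small}
\int_{-1}^{-\varepsilon}\!\!\int\min\{1,|R|+G\}\,d\nu_t\,dt\le\varepsilon,
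\end{equation}
then $|\Rm|\le\varepsilon^{-2}$ on $B_0(y,\varepsilon)\times[-\varepsilon^2,0]$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $\varepsilon_i\to0$. After passing to a subsequence, the monotone functions $\Nash_i$ converge pointwise on $(0,1]$. By \eqref{lower} and (A4), the limit takes values in $[-C,-\varepsilon_0]$. Let $W\le-\varepsilon_0$ be its limit as $\tau\searrow0$. Rescale the $i$th flow parabolically by $\tau_i^{-1}$, where $\tau_i\to0$ sufficiently slowly. Then $\Nash_i(\tau)\to W$ for every $\tau>0$. Also $|R|+G\to0$ in measure with respect to $d\nu_t\,dt$ on each compact interval of negative times. We drop the index $i$ and show that $W\ge0$, which is a contradiction.

\smallskip
\emph{Step 1: almost parallel frames.} All norms are taken with respect to $d\nu_t\,dt$ on compact intervals. The concave functions $\tau\Nash$ tend to a linear function, so (A1) gives $\Rc+\nabla\nabla f-g/2\tau\to0$ in $L^2$. Next,
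\[
\frac d{dt}\int R\,d\nu_t=2\int|\Rc|^2d\nu_t,\qquad\frac d{dt}\int|\psi_p|^2d\nu_t=-2\int|\nabla\psi_p|^2d\nu_t .
\]
By (A1) and the lower bound on $R$, the first identity bounds $\Rc$ in $L^2$. Convergence in measure then gives $R\to0$ in $L^1$. So the monotone functions $\int R\,d\nu_t$ and $\int|\psi_p|^2d\nu_t$ tend to $0$ and $1$. It follows that $\Rc\to0$ and $\nabla\psi_p\to0$ in $L^2$.

Choose a suitable time in $[-2,-1]$ and rescale it to $-1$. With $\nu=\nu_{-1}$, we then have $\int|\nabla f|^2d\nu\le C$ and
\begin{equation}\label{slice}
\nabla\nabla f-\tfrac12g\to0,\qquad\nabla\psi_p\to0,\qquad G\to0\qquad\text{in }L^2(\nu).
\end{equation}

Define $F:T\M\to\mathbb R^{N^2}$ by $F(Y)=N^{-1/2}(\langle Y\cdot\psi_p,\psi_{p'}\rangle)_{p,p'}$. This bundle map is bounded, it is nearly isometric where $G$ is small, and $\nabla F\to0$ in $L^2(\nu)$. By (A3), along a subsequence $FF^*$ tends in $L^1(\nu)$ to a constant matrix. That matrix is an orthogonal projection of rank $n$. Applying $F^*$ to an orthonormal basis of its range gives uniformly bounded vector fields $X_1,\dots,X_n$ with
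\[
\langle X_j,X_m\rangle\to\delta_{jm}\quad\text{and}\quad\nabla X_j\to0\qquad\text{in }L^2(\nu).
\]

\smallskip
\emph{Step 2: Gaussian coordinates.} Define $v:\M\to\mathbb R^n$ by $v_j=2\langle X_j,\nabla f\rangle$. Then $v$ is bounded in $L^2(\nu)$, and $X_j(v_m)\to\delta_{jm}$ in $L^1(\nu)$. For $\Phi\in C_c^\infty(\mathbb R^n)$,
\[
\int X_j(\Phi\circ v)\,d\nu=\int\Phi(v)\big(\tfrac12v_j-\dv X_j\big)d\nu .
\]
The measures $v_*\nu$ are tight, and any weak limit $\omega$ satisfies $\int\partial_j\Phi\,d\omega=\frac12\int z_j\Phi\,d\omega$. This says that $e^{|z|^2/4}\omega$ has zero gradient. Hence
\begin{equation}\label{gauss}
v_*\nu\to\omega=(4\pi)^{-n/2}e^{-|z|^2/4}dz .
\end{equation}
By \eqref{slice}, the gradient $(g-2\nabla\nabla f)(\nabla f)$ of $f-|\nabla f|^2$ tends to zero in $L^1(\nu)$. The mean of this function is $\Nash(1)+\frac n2-\int\Delta f\,d\nu$, which tends to $W$. So (A3) gives
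\begin{equation}\label{const}
f-|\nabla f|^2\to W\qquad\text{in }L^1(\nu).
\end{equation}

\smallskip
\emph{Step 3: comparison on the regular region.} The rescaled $\Omega$ is a large $g_E$-ball on which the curvature tends to zero. It contains a unit $g_E$-ball whose center is within distance $1$ of $y$. On this unit ball and for $-2\le t\le-\frac12$, we have $f\ge-C$ by \eqref{lower}. We also have $f\le\ell\le C$ there, by (A5) and the use of straight paths in $\Omega$.

By Shi's estimates and interior parabolic estimates, the metrics at time $-1$, the functions $f$ and the fields $X_j$ subconverge smoothly on a smaller ball $U$, in suitable coordinates. The density of $\nu$ is bounded below on $U$. So in the limit, the $X_j$ are parallel and orthonormal, $\nabla\nabla f=\frac12g$, and $f=\frac14|v|^2+W$ by \eqref{const}. After shrinking $U$, the map $v$ is an isometry from $U$ onto an open subset of $\mathbb R^n$. It carries $\nu|_U$ to $e^{-W}\omega|_{v(U)}$. By \eqref{gauss} this measure is at most $\omega$, and so $W\ge0$.
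\end{proof}

\section{Pseudolocality for flat regions}\label{S6}

We now show that curvature advances into a flat region at speed at most $CL^{-1}\log(2L/\iota)$. The maximum principle controls the curvature well inside the regular region, and spinors control it at the edge.

\begin{proof}[Proof of Theorem~\ref{main}]
Rescale so that $L=100$; thus $\iota\le100\le r$. Put
\[
\rho=\kappa\iota,\qquad\beta=(n+3)\log\frac1\rho,\qquad T=\frac{c_1}\beta,\qquad V=\frac{31+c_1^{-1}}T .
\]
The constant $c_1=c_1(n)\in(0,1)$ is fixed in Step 5. The constant $\kappa=\kappa(n)>0$ is chosen last. We may therefore assume that $\rho$, $T$ and $\rho^2/T$ are as small as we like. Note that $V\ge31\beta$.

We use three facts about the initial metric.
\begin{itemize}
\item For $z\in B_0(x,r/2+1)$, the ball $B_0(z,\iota/4)$ is Euclidean.
\item For $z\in B_0(x,r/2)$, the ball $B_0(z,30)$ has an orthonormal basis of parallel spinors. Indeed, it is flat, and its fundamental group is generated by loops of length at most $61$.
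\item All time derivatives of $g$ vanish on $B$ at $t=0$. So the flow on $B$ extends smoothly and statically to negative times.
\end{itemize}

Define
\[
h(z,t)=\frac r2-\sqrt{1+d_0(x,z)^2}-Vt,\qquad
\mathcal D=\Big\{h\ge0,\ 0\le t\le\min\{\bar t,\tfrac r{4V}\}\Big\}.
\]
We claim that
\begin{equation}\label{claim}
|\Rm|<e^{-\beta h}\qquad\text{on }\mathcal D .
\end{equation}
This implies the theorem. Indeed, $r/(4V)\ge c\,rL/\log(2L/\iota)$. Up to that time one has $h\ge r/10$ on $B_0(x,r/8)$, and $e^{-\beta r/10}\le r^{-2}$. The bounds on the metric follow as in Step 1.

Suppose that \eqref{claim} fails. Let $(y,t_0)\in\mathcal D$ be a point of equality with $t_0$ minimal. Then $t_0>0$.

\smallskip
\emph{Step 1: the geometry up to time $t_0$.} If $(z,t)\in\mathcal D$ and $t\le t_0$, then $\int_0^t|\Rm|(z,s)\,ds\le1/(\beta V)$. Hence
\begin{equation}\label{bilip}
\tfrac12g(0)\le g(t)\le2g(0)\qquad\text{at }z .
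\end{equation}
Suppose that in addition $h(z,t)\ge1$. Shi's estimate (A7) on $B_0(z,\frac12)\times[t-1,t]$ gives $|\nabla\Rm|\le Ce^{-\beta(h-1/2)}$ at $(z,t)$. The time derivatives of the Levi-Civita and spin connections are bounded by $C|\nabla\Rc|$. Integrating in time, we find that both connections satisfy
\begin{equation}\label{conn}
|\nabla^{g(t)}-\nabla^{g(0)}|\le e^{-\beta(h-1/2)}\qquad\text{at }(z,t).
\end{equation}

\smallskip
\emph{Step 2: the point lies near the edge.} Suppose that $h(y,t_0)\ge1$. Let $\xi$ be the local inverse of $\exp_x$, for $g(0)$, determined by a minimizing geodesic from $x$ to $y$. It is a local isometry, and $|\xi|\ge d_0(x,\cdot)$ with equality at $y$. Let $\tilde h$ be obtained from $h$ by replacing $d_0(x,\cdot)$ with $|\xi|$. Then $b=e^{-\beta\tilde h}$ is smooth and touches $|\Rm|$ from above at $(y,t_0)$, for $t\le t_0$. By \eqref{bilip} and \eqref{conn}, at this point
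\[
(\beta V-2\beta^2-C\beta)\,b\le\Box b\le\Box|\Rm|\le C|\Rm|^2\le Cb .
\]
This is impossible for large $\beta$. Hence $h(y,t_0)<1$, and so
\begin{equation}\label{big}
|\Rm|(y,t_0)\ge e^{-\beta}.
\end{equation}

In particular $d_0(x,y)>20$. Let $\Omega$ be the closed $g(0)$-ball of radius $\rho$ whose center lies at distance $\rho$ from $y$ on a minimizing geodesic to $x$. It is Euclidean, it contains $y$, and $\Omega\times[0,t_0]\subset\mathcal D$.

\smallskip
\emph{Step 3: the integral estimate.} Put $t_1=\max\{0,t_0-T\}$. Let $\sigma_1,\dots,\sigma_N$ be an orthonormal basis of $g(0)$-parallel spinors on $B_0(y,30)$, extended to be constant in time. If $t_1>0$, then $h(\cdot,t_1)\ge VT-30=1+c_1^{-1}$ on this ball. So by Step 1, at time $t_1$ we have \eqref{bilip} and
\[
|\nabla\sigma_p|\le e^{-1/T},\qquad|\Rm|\le e^{-1/T}\qquad\text{on }B_0(y,30).
\]
The same holds trivially if $t_1=0$. The ball $B_{t_1}(y,8)$ lies in $B_0(y,30)$ and has volume at most $C$.

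Apply Proposition~\ref{local} to the flow on $[t_1,t_0]$ and this ball, with $\Lambda=Ce^{-1/T}$ and $a=e^{-1/(2T)}$, and with $\gamma$ a small dimensional multiple of $1/T$. Do this for each $\sigma_p$, obtaining a solution $\psi_p$, and for each $(\sigma_p+\sigma_{p'})/\sqrt2$ with $p\ne p'$. Use the same $u$ and $\chi$ each time. By linearity and polarization,
\begin{equation}\label{tiny}
\sup_{t_1\le t\le t_0}\int_{\{u\le1/8\}}G\,d\mu+\int_{t_1}^{t_0}\!\!\int_{\{u\le1/8\}}|R|\,d\mu\,dt\le e^{-c_2/T}
\end{equation}
for some $c_2=c_2(n)\in(0,\frac12)$ that does not depend on $c_1$. We will have $c_1\le c_2$, so that $e^{-c_2/T}\le\rho^{n+3}$. Since $|\Rm|(y,t)\le1$ for $t\le t_0$, Lemma~\ref{cutoff} gives
\begin{equation}\label{uy}
u(y,t)\le C\sqrt T\le\tfrac1{16}\qquad(t_1\le t\le t_0).
\end{equation}

\smallskip
\emph{Step 4: a rough curvature bound.} With $\varepsilon$ from Lemma~\ref{eps}, we claim that
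\begin{equation}\label{rough}
|\Rm|\le(\varepsilon\rho)^{-2}\qquad\text{on }Q:=B_{t_0}(y,\varepsilon\rho)\times[t_0-\varepsilon^2\rho^2,t_0].
\end{equation}
If $t_0\le2\rho^2$, this follows from Perelman's theorem (A6), applied to the Euclidean balls of radius $\iota/4$ about points of $B_0(y,1)$. Here we use that $\kappa$ is small, and the static extension for negative times.

Suppose that $t_0>2\rho^2$. Then $t_0-t_1\ge2\rho^2$, and $\Omega$ satisfies \eqref{Omega} after rescaling by $\rho^{-2}$. Let $\nu_t$ be the conjugate heat kernel measure based at $(y,t_0)$. Since $\Box u=0$ and $|\nabla u|\le1$, we have $\int(u-u(y,t_0))^2d\nu_t\le2(t_0-t)$. By \eqref{uy} and Chebyshev's inequality,
\[
\nu_t\{u>1/8\}\le512\rho^2\qquad(t\ge t_0-\rho^2).
\]
By \eqref{lower}, $d\nu_t\le C\rho^{-n}d\mu$ when $\varepsilon\rho^2\le t_0-t\le\rho^2$. So \eqref{tiny} bounds the left side of \eqref{small}, for the rescaled flow, by $512\rho^2+C\rho^3\le\varepsilon$. Lemma~\ref{eps} gives \eqref{rough}.

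\smallskip
\emph{Step 5: improvement of the bound.} By \eqref{uy} and \eqref{rough}, the part of $Q$ with $t\ge t_1$ lies in $\{u\le1/8\}$. If $Q$ contains earlier times, then $t_1=0$. In that case the $\psi_p$ are initially parallel near $y$, and they extend smoothly and statically to negative times with $G=Na$.

Rescale $Q$ by $\rho^{-2}$. It has bounded curvature. Its volume is bounded below, because it contains a definite part of $\Omega$. So on a concentric cylinder of half the size, the geometry and all space and time derivatives of the $\psi_p$ are bounded in terms of $n$ and their order. By \eqref{tiny}, the $L^1$ norm of $G$ there is at most $Cs$, where $s=\rho^{-n}e^{-c_2/T}$.

By interpolation, the $C^2$ norms of the functions $\langle\psi_p,\psi_{p'}\rangle-\delta_{pp'}$ are bounded by $C$ times a positive power of $s$. The same then holds for $2|\nabla\psi_p|^2=-\Box|\psi_p|^2$ and, by interpolating again, for $|\nabla\nabla\psi_p|$. The $\psi_p$ are an almost orthonormal basis, and the commutators $[\nabla_i,\nabla_j]\psi_p$ determine $\Rm$. Thus there is $\alpha=\alpha(n)\in(0,1]$, independent of $c_1$, such that
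\[
\rho^2|\Rm|(y,t_0)\le C\big(\rho^{-n}e^{-c_2/T}\big)^\alpha .
\]
We now fix $c_1=\alpha c_2/2$. Then $e^{-\alpha c_2/T}=e^{-2\beta}=\rho^{n+3}e^{-\beta}$, and so $|\Rm|(y,t_0)\le C\rho\,e^{-\beta}$. For small $\kappa$ this contradicts \eqref{big}, which proves \eqref{claim}.
\end{proof}

\section{Appendix: estimates quoted from the literature}\label{S7}

Let $(\M^n,g(t))$ be a Ricci flow on a closed manifold. Write the conjugate heat kernel measure based at $(y,0)$ as $d\nu=(4\pi\tau)^{-n/2}e^{-f}d\mu$, where $\tau=-t$. Its Nash entropy is $\Nash(\tau)=\int f\,d\nu-n/2$.

\begin{enumerate}
\item[(A1)] \cite{P,HN}, \cite[\S5]{Bam}. The function $\Nash$ is nonpositive and nonincreasing, and
\[
(\tau\Nash)''=-2\tau\int\Big|\Rc+\nabla\nabla f-\frac g{2\tau}\Big|^2d\nu,\qquad\int(|\nabla f|^2+R)\,d\nu\le\frac n{2\tau}.
\]
\item[(A2)] \cite[\S\S7, 8]{Bam}. If $R\ge-n/2$ on $\M\times[-1,0]$, then $\Vol_0B_0(y,3)\le Ce^{\Nash(1)}$, and $f\ge\Nash(\tau)-C$ for $0<\tau\le1$.
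\item[(A3)] \cite[\S11]{Bam}. If $\phi$ is $C^1$ and $\int\phi\,d\nu=0$, then $\int|\phi|\,d\nu\le C\sqrt\tau\int|\nabla\phi|\,d\nu$.
\item[(A4)] \cite[\S10]{Bam}, extending \cite{HN}. There is $\varepsilon_0(n)>0$ such that $\Nash(\tau)\ge-\varepsilon_0$ implies $|\Rm|\le(\varepsilon_0^2\tau)^{-1}$ on $B_0(y,\varepsilon_0\sqrt\tau)\times[-\varepsilon_0^2\tau,0]$.
\item[(A5)] \cite[Corollary 9.5]{P}. One has $f\le\ell$, where $\ell$ is the reduced distance from $(y,0)$.
\end{enumerate}

We also use two local curvature estimates for flows that start at time $0$.

\begin{enumerate}
\item[(A6)] \cite[Theorem 10.3]{P}, \cite{Lu}. There is $\varepsilon_1(n)>0$ such that if $\M$ is closed and $B_0(z,s)$ is Euclidean, then $|\Rm|(z,t)\le(\varepsilon_1s)^{-2}$ for $t\le(\varepsilon_1s)^2$.
\item[(A7)] Shi's estimate, in the form of \cite[\S13]{Ham}. Suppose that $B_0(z,s)$ is precompact in a possibly incomplete flow, and that $|\Rm|\le K$ on $B_0(z,s)\times[0,t]$. Then
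\[
|\nabla\Rm|(z,t)\le CK(s^{-2}+t^{-1}+K)^{1/2},
\]
and there are corresponding bounds for the higher derivatives.
\end{enumerate}

\end{document}
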